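\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title{Transfer relations without tameness:\\ reduction to bounded depth for $p$-adic groups}
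\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a connected reductive group over $F$. In the tame case, representations of $G(F)$ are built from characters of twisted Levi subgroups, and Tam and Kaletha found that the construction is governed by the $\chi$-data of Langlands and Shelstad. We make no assumption on $p$ or on ramification, and prove two main results.
\begin{enumerate}[(i)]
\item Every irreducible smooth representation of $G(F)$ comes, through an explicit isomorphism of Hecke algebras, from a regular character and a representation of bounded depth of a twisted Levi subgroup. The bound depends only on $G$ and $F$.
\item The characters of the two representations are related by the transfer factor $\Delta_{\mathrm{II}}$. For $\GL_n$ and a tower of cyclic extensions, wild or not, the resulting rectifier is a product of $\chi$-data.
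\end{enumerate}
It follows that $G(F)$ has only finitely many Bernstein blocks up to equivalence, and that its irreducible unitary characters are uniformly bounded on each compact set of strongly regular elements.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historical background}

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field of order $q$. Howe \cite{Ho-tame} attached a supercuspidal representation of $\GL_n(F)$ to each admissible character of a tamely ramified extension of degree $n$. Bushnell and Henniart \cite{BH-ET} showed that its Langlands parameter is induced from the same character, twisted by an explicit rectifier. Tam \cite{Tam} explained this twist. The rectifier is a product of Langlands--Shelstad $\chi$-data \cite{LS}, and it reflects the transfer factor in the character identity of automorphic induction.

This picture now covers a connected reductive group $G$, provided that $G$ splits over a tame extension and $p$ does not divide the order of its Weyl group.
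\begin{enumerate}[(i)]
\item Every supercuspidal representation arises by Yu's construction \cite{Yu} from generic characters and a depth-zero representation of a twisted Levi subgroup. This is due to Kim \cite{Kim} for large $p$ and to Fintzen \cite{Fin} in general.
\item Every Bernstein block is equivalent to a depth-zero block of a twisted Levi subgroup. This theorem of Adler, Fintzen, Mishra, and Ohara \cite{AFMO} continues the work of Howe and Moy \cite{HM}.
\item Under further restrictions, the characters are known from \cite{AS}, \cite{DS}. Kaletha \cite{Kal}, \cite{Kal-cov} recognized the factor $\Delta_{\mathrm{II}}$ in these formulas and used it to define Langlands parameters. We refer to \cite{FKS} for the endoscopic identities and to \cite{CF} for the comparison with Fargues--Scholze parameters.
\end{enumerate}

Much less is known for the remaining primes. Fintzen and Schwein \cite{FS} construct representations from tame data for every $p$, but these do not exhaust the supercuspidal spectrum. The classifications for $\GL_n$ \cite{BK}, and for classical groups with $p$ odd \cite{St}, include wild representations, but they rest on the linear algebra of those groups. Even for $\GL_n$, the description of the correspondence in \cite{BH-eff} takes the totally wild case as given; see \cite{Ku}, \cite{Moe}, \cite{BH-Car} for prime degree and for Carayol representations. For general $G$, Howe \cite{Ho-Kir} used the orbit method to obtain supercuspidal representations from very regular characters of arbitrary elliptic tori.

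The question is what remains of (i)--(iii) when $G$ and $p$ are arbitrary. A reduction to depth zero cannot be expected, as the exceptional representations of $\GL_2(\mathbb Q_2)$ show. Those, however, are finite in number up to twist. We show that this finiteness is a general phenomenon.

\subsection{Main results}

From now on $G$ is any connected reductive group over $F$, and we write $G$ also for $G(F)$. A \emph{twisted Levi subgroup} $M$ is the centralizer of an $F$-torus, which may be wildly ramified. Write $\fg=\fm\oplus V$, and let $R$ be the set of weights of the connected center of $M$ on $V$. We consider unitary characters $\ph$ of $M$ of the form $\ph(\exp Y)=\psi\langle\xi,Y\rangle$ on a fixed neighborhood of $1$, with $\xi$ central in $\fm$. The \emph{regularity} of $\ph$ is
\[\nu(\ph)=\min_{\alpha\in R}|\alpha(\xi)|,\]
which is $\infty$ if $M=G$. In section \ref{sec:jacobi} we define \emph{levels} $e$. An irreducible representation of $M$ of level $e$ has a non-zero vector fixed by an open subgroup depending only on $e$, so its depth is bounded.

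\subsubsection{The first result}

\begin{thm}\label{thm:A}
\begin{enumerate}[(i)]
\item Fix $M$, a level $e$, and $\chi$-data for $R$. If $\nu(\ph)$ is large enough, an explicit isomorphism of Hecke algebras gives an injection $\rho\mapsto\pi(\ph,\rho)$ from the irreducible representations of $M$ of level $e$ to the irreducible representations of $G$.
\item The representation $\pi(\ph,\rho)$ is supercuspidal (resp.\ square-integrable) if and only if $\rho$ is so and $M$ is elliptic. In the square-integrable case, the formal degrees satisfy
\[\deg\pi(\ph,\rho)=|\det(\ad\xi\,|V)|^{1/2}\deg\rho.\]
\item There is a \emph{finite} set of pairs $(M,e)$ such that every irreducible smooth representation of $G$ is of the form $\pi(\ph,\rho)$ for one of them.
\end{enumerate}
\end{thm}

The precise statements are Theorem \ref{thm:hecke}, Proposition \ref{prop:degree}, and Theorem \ref{thm:exhaust}.

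\begin{cor}\label{cor:finite}
\begin{enumerate}[(i)]
\item Up to twisting by characters, all but finitely many square-integrable representations of $G$ come from proper twisted Levi subgroups.
\item The formal degrees of $G$ lie in finitely many cosets of $q^{\mathbb Z}$.
\item The Bernstein blocks of $G$ fall into finitely many equivalence classes of categories.
\end{enumerate}
\end{cor}

\subsubsection{The second result}

For $m\in M$ regular in $G$, put
\begin{equation}\label{eq:Delta}
\Delta(m)=\lambda_M^{-1}\prod_{\alpha\in\Gamma\backslash R}\chi_\alpha\Big(\det\Big(\frac{\Ad(m)-1}{\alpha(\xi)}\,\Big|\,V_\alpha\Big)\Big).
\end{equation}
Here $\Gamma$ is the absolute Galois group of $F$, and $\lambda_M$ is the explicit fourth root of unity in (\ref{eq:lambda}). On a maximal torus of $M$, the product is the factor $\Delta_{\mathrm{II}}$ of \cite{LS} for the roots outside $M$, with the $a$-data $\alpha(\xi)$.

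\begin{thm}\label{thm:B}
Fix $M$, a level $e$, and a compact set $\Omega$ of strongly regular elements of $G$. If $\nu(\ph)$ is large enough, then for all $\rho$ of level $e$ and all $\gamma\in\Omega$,
\[\Theta_{\pi(\ph,\rho)}(\gamma)=\sum_{m}\frac{\Delta(m)\,\ph(m)\,\Theta_\rho(m)}{|\det(1-\Ad(m)\,|V)|^{1/2}},\]
where $m$ runs through the conjugacy classes of $M$ contained in the class of $\gamma$.
\end{thm}

\begin{cor}\label{cor:bound}
For each compact set $\Omega$ of strongly regular elements there is a constant $C$ such that $|\Theta_\pi(\gamma)|\leq C$ for all $\gamma\in\Omega$ and all irreducible unitary representations $\pi$ of $G$.
\end{cor}

Kim, Shin, and Templier \cite{KST} conjectured that $\Theta_\pi(\gamma)/\deg\pi$ tends to zero along the discrete series, and proved this for Yu's representations. At strongly regular elements, Corollary \ref{cor:bound} gives the bound $O(1/\deg\pi)$ for all $G$ and $p$.

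Finally we return to $G=\GL_n$, with $M=\GL_m(E)$ and $n=m[E:F]$. The set $\Gamma\backslash R$ is then the set of non-trivial double cosets $[g]$ in $\Gamma_E\backslash\Gamma/\Gamma_E$. As in \cite{Tam}, put
\begin{equation}\label{eq:mu}
\mu=\prod_{[g]}\chi_g|_{E^\times}.
\end{equation}

\begin{thm}\label{thm:C}
Suppose that $E/F$ is a tower of cyclic extensions, for instance a Galois extension, with arbitrary ramification. Let $\rho$ be a supercuspidal representation of $\GL_m(E)$ with Langlands parameter $\tau$. If $\ph$ is a sufficiently regular character of $E^\times$, then the Langlands parameter of $\pi(\ph\circ\det,\rho)$ is $\Ind_{E/F}(\tau\otimes\ph\mu^m)$.
\end{thm}

We state the limits of these results. The proofs use characteristic zero in an essential way, and the constants are not made effective. We do not describe the representations of bounded depth to which everything is reduced. We identify Langlands parameters only in the setting of Theorem \ref{thm:C}.

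\subsection{Outline of the article}

The idea is to rescale $V$ by $|\alpha(\xi)|^{-1/2}$ in the direction of each $\alpha\in R$. As $\nu(\ph)$ grows, the group $G$ near $M$ converges to the semidirect product of $M$ with a fixed Heisenberg group. All the losses caused by wild ramification are bounded, so they disappear in this limit.

Section \ref{sec:setup} introduces the limit and its Weil representation, and section \ref{sec:lemmas} proves the convergence. Section \ref{sec:hecke} turns the convergence into an exact isomorphism of Hecke algebras. We prove exhaustion in section \ref{sec:exhaust}, the character formula in section \ref{sec:char}, and Theorem \ref{thm:C} in section \ref{sec:rect}.

Several ingredients are borrowed. The use of a Weil representation on $\fg/\fm$ goes back to \cite{Ho-tame}, \cite{Du}, \cite{Yu}, and the passage to a limit is in the spirit of \cite{NV}. Kazhdan \cite{Kaz} used the finite presentation of a Hecke algebra in a similar way to compare close local fields. The proof of exhaustion adapts the minimal $K$-type argument of \cite{HM}, \cite{MP}.

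\section{Basic setup}\label{sec:setup}

In this section we fix the following objects:
\begin{enumerate}[(i)]
\item the ring of integers $\fo$, a prime element $\varpi$, and a non-trivial additive character $\psi$ of $F$;
\item the normalized absolute value of $F$, extended to $\bar F$;
\item an embedding $G\subseteq\GL_N$, the sup norm $|X|$ on $\fg$, and the form $\langle X,Y\rangle=\tr(XY)$.
\end{enumerate}
The form is non-degenerate on the Lie algebra of every connected reductive subgroup. For a lattice $L\subset\fg$ we write $L^\perp=\{X\in\fg:\psi\langle X,L\rangle=1\}$.

\subsection{Lattices}\label{sec:lattices}

Call an $\fo$-lattice $L$ in the Lie algebra of an algebraic subgroup \emph{small} if $L\subseteq p^2\mathrm M_N(\fo)$ and $[L,L]\subseteq p^2L$. The standard estimates for the Campbell--Hausdorff series \cite[II, \S8]{Bou} give the following facts for small $L$.
\begin{enumerate}[(L1)]
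\item The set $\exp L$ is a compact group, and $\exp:L\to\exp L$ is a bijection taking a Haar measure to a Haar measure.
\item We have $\log(\exp X\exp X')\in X+X'+\frac12[L,L]$ for $X,X'\in L$.
\item If $L=L_1\oplus\cdots\oplus L_r$, then multiplication $\exp L_1\times\cdots\times\exp L_r\to\exp L$ is bijective.
\end{enumerate}
We also use the orbit method for uniform pro-$p$ groups, in the following form; see \cite{Ho-Kir} and, for small primes, \cite[Theorem 2.12]{JZ} and \cite{BS}.
\begin{enumerate}[(L1)]\setcounter{enumi}{3}
\item If $\sigma$ is an irreducible smooth representation of $\exp L$, then on $2L$ the function $X\mapsto\tr\sigma(\exp X)$ is a positive multiple of the sum of the additive characters in one coadjoint orbit.
\end{enumerate}

\subsection{Root systems and regular characters}\label{sec:roots}

There are finitely many conjugacy classes of maximal tori in $G$, and hence of twisted Levi subgroups. Let $M$ be one such subgroup, $Z$ its connected center, and $V$ the orthogonal complement of $\fm=\fz\oplus[\fm,\fm]$. We write $mv$ for $\Ad(m)v$. We call $M$ \emph{elliptic} if $M$ and $G$ have the same maximal split central torus.

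Let $V\otimes\bar F=\bigoplus_{\alpha\in R}V_\alpha$ be the decomposition under $Z$. The weights are non-zero, and we regard them as linear forms on $\fz$. Let $F_\alpha$ and $F_{\pm\alpha}$ be the fields of definition of $\alpha$ and of $\{\pm\alpha\}$. Call $\alpha$ \emph{symmetric} if these differ, and in that case let $\kappa_\alpha$ be the quadratic character of $F_{\pm\alpha}^\times$ attached to $F_\alpha$.

As in \cite{LS}, \emph{$a$-data} are a $\Gamma$-equivariant family $a_\alpha\in F_\alpha^\times$ with $a_{-\alpha}=-a_\alpha$. Likewise \emph{$\chi$-data} are a $\Gamma$-equivariant family of unitary characters $\chi_\alpha$ of $F_\alpha^\times$ with $\chi_{-\alpha}=\chi_\alpha^{-1}$, such that $\chi_\alpha$ extends $\kappa_\alpha$ when $\alpha$ is symmetric. We fix $\chi$-data for each $M$.

Call $a$ and $a'$ equivalent if $a_\alpha=t_\alpha t_{-\alpha}a'_\alpha$ for a $\Gamma$-equivariant family $t_\alpha\in F_\alpha^\times$. There are finitely many classes, and we fix a representative $a$ of each. It defines an $M$-invariant symplectic form on $V$,
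\[b(v,w)=\sum_{\alpha\in R}a_\alpha\langle v_\alpha,w_{-\alpha}\rangle.\]

Fix a small lattice $L_M\subset\fm$. By a \emph{regular character} of $M$ we mean a unitary character $\ph$, together with an element $\xi\in\fz$, such that
\[\ph(\exp Y)=\psi\langle\xi,Y\rangle\ \text{ for }Y\in L_M,\qquad\text{and}\qquad\nu(\xi):=\min_{\alpha\in R}|\alpha(\xi)|\neq0.\]
The form $\langle\xi,\cdot\rangle$ factors through the Lie algebra of the torus $M/M_{\mathrm{der}}$. So, after shrinking $L_M$, every such $\xi$ belongs to some $\ph$. We write $\nu=\nu(\ph)=\nu(\xi)$ and $\eps=\nu^{-1/2}$.

The phrase \emph{$\ph$ is sufficiently regular} means that $\nu$ exceeds a constant depending only on the objects fixed before $\ph$. The constants in $O(\cdot)$ and $\asymp$ depend only on those objects.

The family $\alpha(\xi)$ is a set of $a$-data. Let $a$ represent its class. We say that $\ph$ has \emph{class} $a$, and we choose an equivariant family $t_\alpha$ with
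\[\alpha(\xi)t_\alpha t_{-\alpha}=a_\alpha,\qquad q^{-1}\leq|t_\alpha/t_{-\alpha}|\leq q.\]
Let $t$ be the automorphism of $V$ acting on $V_\alpha$ by $t_\alpha$. It is defined over $F$, commutes with $M$, and satisfies
\begin{equation}\label{eq:b}
\langle\xi,[tv,tw]\rangle=b(v,w).
\end{equation}
We have $|t_\alpha|\asymp|\alpha(\xi)|^{-1/2}$. The ultrametric inequality therefore gives
\begin{equation}\label{eq:key}
|t_\alpha|=O(\eps),\qquad\min_i|t_{\alpha_i}|=O(|t_\alpha|)\ \text{ whenever }\alpha=\alpha_1+\cdots+\alpha_k\text{ with }\alpha,\alpha_i\in R.
\end{equation}
The constants do not depend on $k$. The numbers $|\alpha(\xi)|$ are not assumed to be comparable with each other.

\subsection{The symplectic module and the transfer factor}

Fix $M$ and $a$. Let $\omega$ be the irreducible smooth Heisenberg representation of $(V,b)$, so that
\[\omega(v)\omega(w)=\psi(\tfrac12b(v,w))\,\omega(v+w).\]
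Let $dv$ be self-dual for $\psi\circ b$. The coefficients of $\omega$ are compactly supported, its formal degree is $1$, and $\tr\int f(v)\omega(v)dv=f(0)$ for $f\in C_c^\infty(V)$. Call a lattice $\Lambda\subset V$ \emph{isotropic} if $\psi(\frac12b(\Lambda,\Lambda))=1$. The average $P_\Lambda$ of $\omega$ over such a lattice is a projector onto the finite-dimensional space $\omega^\Lambda$.

If $\alpha$ is symmetric, the sum of the conjugates of $V_\alpha$ descends to a subspace of $V$. This is a vector space over $F_\alpha$, of dimension $d_\alpha=\dim V_\alpha$, with the hermitian form $h_\alpha(v,w)=\langle v_\alpha,w_{-\alpha}\rangle$. Let $\lambda_\alpha$ be the Weil index of the norm form of $F_\alpha/F_{\pm\alpha}$ for the character $\psi\circ\tr_{F_{\pm\alpha}/F}$. This is the Langlands constant of that extension. We put
\begin{equation}\label{eq:lambda}
\lambda_M=\prod_{\alpha\in\Gamma\backslash R,\ \text{symmetric}}\lambda_\alpha^{d_\alpha}\,\kappa_\alpha(\det h_\alpha).
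\end{equation}
The factor (\ref{eq:Delta}) depends only on the class of the $a$-data, so we may replace $\alpha(\xi)$ by $a_\alpha$ in it. We abbreviate
\[\Theta_\omega(m)=\Delta(m)\,|\det(1-m\,|V)|^{-1/2}.\]

The next proposition combines the splitting of the metaplectic cover over unitary groups \cite{Kud} with the character formula of \cite{Ho-char}, \cite{Th}. We give the computation in order to fix the normalization.

\begin{prop}\label{prop:weil}
There is a smooth unitary representation of $M$ on the space of $\omega$ such that $\omega(m)\omega(v)\omega(m)^{-1}=\omega(mv)$, with the following property. If $1-m$ is invertible on $V$, then $\tr(P_\Lambda\omega(m))=\Theta_\omega(m)$ for all sufficiently small $\Lambda$, locally uniformly in $m$.
\end{prop}

\begin{proof}
We may treat each orbit of $\Gamma\times\{\pm1\}$ in $R$ separately and take the tensor product. Let $\alpha$ lie in the orbit. If it is symmetric, put $E=F_\alpha$, $\chi=\chi_\alpha$, and $a=a_\alpha$. Otherwise put $E=F_\alpha\times F_\alpha$, $\chi=(\chi_\alpha,\chi_{-\alpha})$, and $a=(a_\alpha,a_{-\alpha})$, and set $\kappa_\alpha=1$, $\lambda_\alpha=1$. In both cases $V$ is a hermitian $E$-module $(V,h)$, we have $b=\tr_{E/F}(ah)$, and $M$ acts through the unitary group $\mathrm U(h)$.

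For $u\in\mathrm U(h)$ with $u-1$ invertible, put
\begin{align*}
T(u)&=|{\det}_F(u-1)|^{1/2}\int_V\omega(uv)\omega(-v)\,dv\\
&=|{\det}_F(u-1)|^{-1/2}\int_V\psi\big(\tfrac12b((u-1)^{-1}x,x)\big)\,\omega(x)\,dx.
\end{align*}
The first expression shows that $T(u)\omega(v)=\omega(uv)T(u)$. The second shows that $\tr(P_\Lambda T(u))=|\det_F(u-1)|^{-1/2}$ for small $\Lambda$. By \cite{Ho-char}, this is the absolute value of the trace of a unitary operator implementing $u$, so $T(u)$ is unitary.

Suppose that $u-1$, $u'-1$, and $uu'-1$ are invertible. Then $T(u)T(u')=c\,T(uu')$ for a scalar $c$. Comparing the kernels at $x=0$, we find that $c$ is the Weil index of $\frac12b(Sx,x)$, where
\[S=(u-1)^{-1}+(u'-1)^{-1}+1=(u-1)^{-1}(uu'-1)(u'-1)^{-1}.\]
The operator $S$ is skew-adjoint, so $\frac12b(Sx,x)$ is the trace from $F_{\pm\alpha}$ of the hermitian form $h(aSx,x)$. By diagonalizing this form we get
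\[c=c_0\,\chi({\det}_E(aS))=c_0\,\frac{\delta(uu')}{\delta(u)\delta(u')},\qquad c_0=\lambda_\alpha^{d_\alpha}\kappa_\alpha(\det h),\quad\delta(u)=\chi\Big({\det}_E\frac{u-1}{a}\Big).\]
Hence $u\mapsto c_0^{-1}\delta(u)T(u)$ is multiplicative wherever it is defined. By the group chunk lemma \cite[no.~42]{Weil}, it extends from this dense open set to a representation of $\mathrm U(h)$. The extension is smooth because it is so on an open set. Its pullback to $M$ has the required traces.
\end{proof}

\subsection{The Jacobi algebra, levels, and types}\label{sec:jacobi}

Write the elements of $V\times M$ as symbols $x=[v]m$, multiplied by the rules
\[[v][w]=\psi(\tfrac12b(v,w))[v+w],\qquad m[v]=[mv]m.\]
Fix a Haar measure $dm$. The \emph{Jacobi algebra} $\cJ$ is $C_c^\infty(V\times M)$, where $f$ stands for $\int f(v,m)[v]m\,dv\,dm$. Thus $x=[v]m$ acts on it by
\begin{equation}\label{eq:xf}
(xf)(w,n)=\psi(\tfrac12b(v,w))\,f(m^{-1}(w-v),m^{-1}n).
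\end{equation}
The involution is $f^*(v,m)=\overline{f(-m^{-1}v,m^{-1})}$, and $(f^*f)(0,1)=\|f\|_2^2$. By the Stone--von Neumann theorem and Proposition \ref{prop:weil}, the functor $\rho\mapsto\rho\otimes\omega$ is an equivalence from smooth representations of $M$ to non-degenerate $\cJ$-modules.

Fix a maximal split torus $A$ of $M$. A \emph{level} is a pair $(L,\Lambda)$ such that
\begin{enumerate}[(i)]
\item $L\subseteq L_M$ is a small lattice in $\fm$ and $\Lambda$ is an isotropic lattice in $V$, with $[L,\Lambda]\subseteq p^2\Lambda$;
\item both lattices are the sums of their intersections with the weight spaces of $A$.
\end{enumerate}
We identify the level with the idempotent $e\in\cJ$ given by the normalized characteristic function of $\Lambda\times\exp L$. Multiplying one fixed level by $\varpi^j$ gives a cofinal sequence of levels $e_j$.

An irreducible representation $\rho$ \emph{has level $e$} if the space
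\[e(\rho\otimes\omega)=\mathrm{Hom}_M\big(\text{c-}\!\Ind_{\exp L}^M(\omega^\Lambda)^\vee,\rho\big)\]
is non-zero. The algebra $e\cJ e$ is opposite to the endomorphism algebra of this finitely generated projective representation. By Bernstein's finiteness theorem \cite{BD}, it is a finite module over a finitely generated central subalgebra. In particular:
\begin{equation}\label{eq:finite}
\begin{gathered}
e\cJ e\text{ is finitely presented, it has finitely many central idempotents,}\\
\text{and its simple modules have bounded dimension.}
\end{gathered}
\end{equation}

Let $\ph$ be sufficiently regular of class $a$, and put $\fk=L\oplus t\Lambda$. By (\ref{eq:key}), the elements of $[t\Lambda,t\Lambda]$ have $\fm$-component $O(\eps^2)$ and $V$-component $t\cdot O(\eps)$. Hence $\fk$ is small. By (\ref{eq:b}) and $\langle\xi,[\fm,\fg]\rangle=0$, we have $\psi\langle\xi,\frac12[\fk,\fk]\rangle=1$. So
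\[K=\exp\fk=\exp(t\Lambda)\exp L,\qquad\theta(\exp X)=\psi\langle\xi,X\rangle\]
define a compact open subgroup of $G$ and a character of it. We call $(K,\theta)$ the \emph{type} $(\ph,e)$, without claiming that it is a type in the sense of Bushnell and Kutzko.

\begin{rmk}\label{rmk:change}
Let $\ph'$ be another regular character of $M$, of any class, with $\xi'=\xi+O(1)$, and let $e'$ be a fixed level. Then $|t'_\alpha|\asymp|t_\alpha|$. So for some fixed $j$ the type $(\ph,e_j)$ is a restriction of the type $(\ph',e')$. The same holds if the latter has first been transported to $M$ by conjugation with a fixed element of $G$.\qed
\end{rmk}

\section{Three lemmas}\label{sec:lemmas}

The first lemma compares the multiplication in $G$ with that in the Heisenberg group. The second moves elements near $\xi$ into $\fm$. The third determines the intertwining of types.

\begin{lemma}\label{lem:contract}
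Fix a compact set $B\subset V$. If $\ph$ is sufficiently regular, then for $v,w\in B$ we have
\[\exp(tv)\exp(tw)=\exp(tu)\exp(Y),\qquad u\in V,\ Y\in\fm,\]
where the three functions $u-v-w$, $Y$, and $\langle\xi,Y\rangle-\frac12b(v,w)$ are $O(\eps)$ and have Lipschitz constants $O(\eps)$ on $B\times B$.
\end{lemma}

\begin{proof}
Near the origin of $V\times V$, the equation $\exp X_1\exp X_2=\exp U\exp Y$ defines convergent power series $U$ and $Y$ with values in $V$ and $\fm$. Their leading terms are $X_1+X_2$ and $\frac12[X_1,X_2]_\fm$.

Expand them in the coordinates given by a basis of weight vectors of $Z$. The coefficient $y$ of a monomial of degree $k$ satisfies $|y|\leq C^k$. If the variables of the monomial belong to the weights $\alpha_1,\dots,\alpha_k$, then $y$ has weight $\sum\alpha_i$, by equivariance. The substitution $X_1=tv$, $X_2=tw$ multiplies $y$ by $\prod t_{\alpha_i}$. By (\ref{eq:key}), and after enlarging $C$, the coefficients of degree $k\geq2$ in $u=t^{-1}U$ and in $Y$ are at most $C^k\eps^{k-1}$.

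The quadratic part of $\langle\xi,Y\rangle$ is $\frac12b(v,w)$. Let $y$ be a non-zero coefficient of $Y$ of degree $k\geq3$, so that $\sum\alpha_i=0$. Suppose that $\zeta\in\fz\otimes\bar F$ is killed by all the $\alpha_i$, and let $\mathfrak l$ be its centralizer. Then $[\mathfrak l,\mathfrak l]$ contains all the $V_{\alpha_i}$ and is the sum of its intersections with $V\otimes\bar F$ and $\fm\otimes\bar F$. We can compute $y$ inside this subalgebra, so $y\in[\mathfrak l,\mathfrak l]$ and $\langle\zeta,y\rangle=0$.

Thus the linear form $\langle\cdot,y\rangle$ on $\fz\otimes\bar F$ lies in the span of the $\alpha_i$. As $R$ has finitely many subsets, we get
\[|\langle\xi,y\rangle|=O\big(|y|\max_i|\alpha_i(\xi)|\big).\]
Since $\sum\alpha_i(\xi)=0$, the maximum is attained for at least two indices, and the two corresponding factors $t_{\alpha_i}$ cancel it. The coefficients of degree $k\geq3$ in $\langle\xi,Y\rangle$ are therefore at most $C^k\eps^{k-2}$. These bounds on coefficients give the lemma.
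\end{proof}

\begin{lemma}\label{lem:slice}
Fix a lattice $B\subset V$. There is $c>0$ with the following property. If $\nu(\xi)$ is large enough, $w\in B$, and $Y\in\fm$ satisfies $|Y|\leq c\,\nu(\xi)$, then there is $v\in B$ such that
\[\Ad(\exp tv)(\xi+Y+[\xi,tw])=\xi+Y+Y',\qquad Y'\in\fm,\quad Y'=O(1).\]
\end{lemma}

\begin{proof}
Give $\fg$ the norm $\|X\|=\max(|X_\fm|,\max_\alpha|t_\alpha||X_\alpha|)$, so that $\|[\xi,tw]\|\asymp|w|$. For $v\in B$, the operator $S=\ad(tv)$ has the following blocks with respect to $\fm\oplus V$.
\begin{enumerate}[(i)]
\item The block $\fm\to\fm$ is zero, and the block $\fm\to V$ has norm $O(\eps^2)$.
\item The block $V\to\fm$ has norm $O(1)$.
\item The block $V_\beta\to V_{\alpha+\beta}$ has norm $O(|t_{\alpha+\beta}t_\alpha/t_\beta|)$. This is $O(\eps)$, by (\ref{eq:key}) applied to $\beta=(\alpha+\beta)-\alpha$.
\end{enumerate}
Hence $\|S\|=O(1)$ and $\|S^2\|=O(\eps)$, and the same holds for a product of two such operators. Moreover $S\xi=-[\xi,tv]$ and $\|SY\|=O(\eps^2|Y|)=O(c)$.

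Expand $\exp(S)(\xi+Y+[\xi,tw])$. Its $\fm$-component is $\xi+Y+O(1)$. Its $V$-component is $[\xi,t(w-v+r(v))]$, where $r$ and its Lipschitz constant on $B$ are $O(\eps+c)$. If $\eps$ and $c$ are small, then $v\mapsto w+r(v)$ is a contraction of $B$. Its fixed point is the required element.
\end{proof}

\begin{lemma}\label{lem:intertwine}
Fix twisted Levi subgroups $M$ and $M'$, levels $e$ and $e'$, and a bound for the elements $Y$ and $Y'$ below. Let $\ph$ and $\ph'$ be sufficiently regular characters of $M$ and $M'$.
\begin{enumerate}[(i)]
\item Suppose that $n\in G$ and $\Ad(n)(\xi'+Y')=\xi+Y$, with $Y\in\fm$ and $Y'\in\fm'$ bounded. Then $nM'n^{-1}=M$ and $\Ad(n)\xi'=\xi+O(1)$. If $(M',\xi')=(M,\xi)$, then $n\in M$.
\item Suppose that $g\in G$ intertwines the types $(\ph',e')$ and $(\ph,e)$. Then $g=\exp(tv)\,n\exp(t'v')$, where $v$ and $v'$ are $O(1)$ and $n$ satisfies the conclusions of (i).
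\end{enumerate}
\end{lemma}

\begin{proof}
(i) The eigenvalues of $\ad(\xi+Y)$ are bounded on $\fm$ and have absolute value at least $\nu(\xi)$ on $V$. So $\fm$ is the sum of the generalized eigenspaces for the bounded eigenvalues, and the same holds for $\fm'$. Hence $nM'n^{-1}=M$. The elements with this property form finitely many cosets $Mn$, and the map $\Ad(n):\fz'\to\fz$ depends only on the coset. Taking central components gives $\Ad(n)\xi'=\xi+O(1)$.

Suppose now that the two pairs are equal. Then $\Ad(n)|_\fz$ has bounded finite order. The average $\xi_0$ of $\xi$ under its powers is fixed by $n$, and $\xi_0=\xi+O(1)$. So no $\alpha\in R$ vanishes at $\xi_0$. In characteristic zero the centralizer of a semisimple element of $\fg$ is connected. The centralizer of $\xi_0$ is therefore $M$, and $n\in M$.

(ii) The characters $\psi\langle\xi,\cdot\rangle$ and $\psi\langle\Ad(g)\xi',\cdot\rangle$ agree on $\fk\cap\Ad(g)\fk'$. Hence $\xi+\fk^\perp$ meets $\Ad(g)(\xi'+\fk'^\perp)$. By (\ref{eq:b}), the lattice $\fk^\perp$ is the sum of a fixed lattice in $\fm$ and of $[\xi,t\Lambda^\#]$, where $\Lambda^\#$ is the dual of $\Lambda$ for $\psi\circ b$. Apply Lemma \ref{lem:slice} on both sides, and then (i).
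\end{proof}

\section{Comparing Hecke algebras}\label{sec:hecke}

We prove parts (i) and (ii) of Theorem \ref{thm:A}. We first compare individual functions in section \ref{sec:transferfn}, and then whole algebras in section \ref{sec:iso}. Throughout, $M$ and $a$ are fixed and $\ph$ has class $a$.

\subsection{Transfer of functions}\label{sec:transferfn}

Let $dX$ be the measure on $V$ that is self-dual for $\psi\langle\cdot,\cdot\rangle$. For $X$ in a fixed neighborhood of $0$ in $V$ and $m\in M$, the map $(X,m)\mapsto\exp(X)m$ is an open embedding, and it takes $dX\,dm$ to the restriction of a Haar measure $dg$. We use $dg$ to define the Hecke algebra $\cH=C_c^\infty(G)$. Put
\[D=|\det(\ad\xi\,|V)|^{1/2}.\]
By (\ref{eq:b}), we have $dX=D^{-1}dv$ when $X=tv$. For $f\in\cJ$ and $\ph$ sufficiently regular, define $f^G\in\cH$ by
\[f^G(\exp(tv)m)=D\,\ph(m)^{-1}f(v,m),\]
extended by zero outside this chart. For $x=[v]m$, let $x^G$ be $\ph(m)^{-1}$ times the point mass at $\exp(tv)m$. Then $f^G=\int f(x)x^G\,dv\,dm$. For a level $e$, the function $e^G$ is the idempotent of the type $(\ph,e)$.

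\begin{prop}\label{prop:local}
Fix $f,f'\in\cJ$ and a compact set $\cC\subset V\times M$. If $\ph$ is sufficiently regular, then for all $x\in\cC$,
\[(xf)^G=x^Gf^G,\quad(fx)^G=f^Gx^G,\quad(f'f)^G=f'^Gf^G,\quad(f^*)^G=(f^G)^*,\quad f^G(1)=Df(0,1).\]
\end{prop}

\begin{proof}
The last two identities follow from the definition. The second and third follow from the first, by taking adjoints and by integrating over $x$.

Let $x=[v]m$. By Lemma \ref{lem:contract}, both sides of the first identity are supported on elements $g=\exp(tw)n$ with $(w,n)$ in a fixed compact set. For such $g$, the same lemma gives
\[(\exp(tv)m)^{-1}g=\exp(t\,m^{-1}u)\,m^{-1}\exp(Y)\,n,\]
with $u=w-v+O(\eps)$, $Y=O(\eps)$, and $\ph(\exp Y)=\psi(-\frac12b(v,w))$. As $f$ is locally constant, we get
\[(x^Gf^G)(g)=D\,\ph(n)^{-1}\psi(\tfrac12b(v,w))\,f(m^{-1}(w-v),m^{-1}n).\]
By (\ref{eq:xf}), this is $(xf)^G(g)$.
\end{proof}

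\subsection{The isomorphism}\label{sec:iso}

\begin{thm}\label{thm:hecke}
Fix a level $e$. For every sufficiently regular $\ph$ there is an isomorphism of algebras with involution
\[\Phi:e\cJ e\longrightarrow e^G\cH e^G\]
such that $\Phi(f)(1)=Df(0,1)$ for all $f$. For each fixed $f\in e\cJ e$, we have $\Phi(f)=f^G$ when $\ph$ is sufficiently regular.
\end{thm}

\begin{proof}
Let $A_0$ be the group of elements $\lambda(\varpi)$, where $\lambda$ runs through the cocharacters of $A$. By the Cartan decomposition, $M=CA_0C$ for a compact set $C$.

\emph{Step 1: supports.} We claim that there is a compact set $\cC\subset V\times M$, independent of $\ph$, such that the two algebras are spanned respectively by
\begin{equation}\label{eq:span}
e\,xsy\,e\qquad\text{and}\qquad e^Gx^Gs^Gy^Ge^G,\qquad x,y\in\cC,\ s\in A_0.
\end{equation}
For $e^G\cH e^G$ this follows from Lemma \ref{lem:intertwine}(ii). For $e\cJ e$, suppose that $e[v]me\neq0$. Then $\psi(b(v,\cdot))$ is trivial on $\Lambda\cap m\Lambda$, so $v\in\Lambda^\#+m\Lambda^\#$. Hence $[v]m$ is a multiple of $[v_1]m[v_2]$ with $v_1,v_2\in\Lambda^\#$, which proves the claim.

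\emph{Step 2: a homomorphism.} Choose a level $e'$ so deep that $ee'=e'e=e$, $exe'=ex$, and $e'xe=xe$ for all $x\in\cC$. By (\ref{eq:finite}), the algebra $e'\cJ e'$ has a presentation with finitely many generators $f_i$ and finitely many relations. The relations involve only finitely many products of fixed functions. By Proposition \ref{prop:local}, the $f_i^G$ satisfy them when $\ph$ is sufficiently regular. We obtain a unital homomorphism
\[\Phi:e'\cJ e'\to e'^G\cH e'^G,\qquad f_i\mapsto f_i^G.\]
Any fixed $f$ is a polynomial in the $f_i$, so $\Phi(f)=f^G$ for sufficiently regular $\ph$. Applying this to the $f_i^*$ shows that $\Phi$ respects the involutions. The elements $e$, $ex$, and $xe$, for $x\in\cC$, span a finite-dimensional space. So we may also assume that they are sent to $e^G$, $e^Gx^G$, and $x^Ge^G$.

\emph{Step 3: the split torus.} We claim that
\begin{equation}\label{eq:torus}
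\Phi(e'se')=e'^Gs^Ge'^G\qquad\text{for \emph{all} }s\in A_0.
\end{equation}
The weights of $A$ on $\fg$ cut $A_0\otimes\mathbb R$ into finitely many closed chambers. The points of $A_0$ in one chamber form a finitely generated monoid.

Fix a chamber. The lattice of the type $(\ph,e')$ decomposes as $\fk^+\oplus\fk^0\oplus\fk^-$, according to the signs of the weights on the interior of the chamber. By (L3), its group is $K^+K^0K^-$. The character $\theta$ is trivial on $K^\pm$, because $\xi$ has weight zero. For $s$ in the monoid we have $sK^+s^{-1}\subseteq K^+$ and $s^{-1}K^-s\subseteq K^-$, and $s$ centralizes $K^0$. It follows that
\[e'^Gs_1^Ge'^Gs_2^Ge'^G=e'^G(s_1s_2)^Ge'^G\]
for $s_1,s_2$ in the monoid. The same argument for the group $\Lambda\rtimes\exp L$ of the level $e'$ gives $e's_1e's_2e'=e's_1s_2e'$.

Both sides of (\ref{eq:torus}) are thus multiplicative on each monoid. By Step 2 they agree on the finitely many generators when $\ph$ is sufficiently regular. This proves the claim.

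\emph{Step 4: bijectivity.} We have $e\,xsy\,e=(ex)(e'se')(ye)$. By Steps 2 and 3, the map $\Phi$ sends the first element of (\ref{eq:span}) to the second. So it maps $e\cJ e$ onto $e^G\cH e^G$.

The second element of (\ref{eq:span}) is supported in $C'sC'$, for a compact set $C'\subset G$ independent of $\ph$. So both elements vanish at the identity unless $s$ lies in a fixed finite set. The elements with $s$ in that set span a fixed finite-dimensional space, on which we may assume that $\Phi(f)=f^G$. Therefore $\Phi(f)(1)=Df(0,1)$ for all $f\in e\cJ e$. Applying this to $f^*f$ gives $\|\Phi(f)\|_2^2=D\|f\|_2^2$, so $\Phi$ is injective on $e\cJ e$.
\end{proof}

For an irreducible $\rho$ of level $e$, we define $\pi(\ph,\rho)$ as the irreducible representation $\pi$ of $G$ for which $e^G\pi$ corresponds to $e(\rho\otimes\omega)$ under $\Phi$. This is a bijection onto the set of irreducible representations containing the type $(\ph,e)$.

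The isomorphisms for $e$ and for a fixed deeper level agree on generators of $e\cJ e$ when $\ph$ is sufficiently regular. They then define the same $\pi(\ph,\rho)$. Every $f\in\cJ$ lies in some $e_j\cJ e_j$. Hence, for fixed $e$ and $f\in\cJ$ and for sufficiently regular $\ph$,
\begin{equation}\label{eq:trace}
\tr\pi(\ph,\rho)(f^G)=\tr(\rho\otimes\omega)(f)\qquad\text{for all }\rho\text{ of level }e.
\end{equation}

\subsection{Supercuspidality and formal degrees}

Let $Z_0\subseteq A_0$ be the lattice defined by the maximal split central torus of $G$. We compute formal degrees on $G/Z_0$ and $M/Z_0$, with the measures $dg$ and $dm$.

\begin{prop}\label{prop:degree}
The representation $\pi=\pi(\ph,\rho)$ is supercuspidal (resp.\ square-integrable) if and only if $\rho$ is so and $M$ is elliptic. In the square-integrable case, $\deg\pi=D\deg\rho$.
\end{prop}

\begin{proof}
Corresponding coefficients of $\rho\otimes\omega$ and of $\pi$ take the same values on the two elements (\ref{eq:span}). So one is compactly supported modulo $Z_0$ if and only if the other is.

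For a unitary character $\zeta$ of $Z_0$, consider the seminorm on $e\cJ e$ whose square is $\sum_{z\in Z_0}\zeta(z)(f^*f)(0,z)$. Consider the analogous seminorm on $e^G\cH e^G$ for the character $\zeta\ph$. By (\ref{eq:torus}) we have $\Phi(ze)=z^Ge^G$, so $\Phi$ multiplies the square of the seminorm by $D$. Now $\pi$, with central character $\zeta\ph$ on $Z_0$, is square-integrable exactly when $f\mapsto\tr\pi(f)$ is bounded for this seminorm. By Schur orthogonality, the square of the norm of this functional is then $\dim(e^G\pi)/\deg\pi$. The same holds for $\rho\otimes\omega$. So the two are square-integrable together, and $\deg\pi=D\deg(\rho\otimes\omega)$.

Finally, take a coefficient of $\rho\otimes\omega$ given by pure tensors. The integral over $V$ of the square of its absolute value is a non-zero constant times that square for a coefficient of $\rho$. Hence $\rho\otimes\omega$ has compactly supported, or square-integrable, coefficients modulo $Z_0$ exactly when $\rho$ does. The formal degrees are equal, because $\omega$ has formal degree $1$. Either property of $\rho$ forces $M$ to be elliptic.
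\end{proof}

\section{Exhaustion}\label{sec:exhaust}

We prove part (iii) of Theorem \ref{thm:A}, and Corollary \ref{cor:finite}. We attach a subset of $\fg$ to each representation in section \ref{sec:spectrum}, and find a nearly semisimple point of it in section \ref{sec:sequences}.

\subsection{The spectrum of a representation}\label{sec:spectrum}

Put $L_0=\fg\cap p^3\mathrm M_N(\fo)$. Let $\pi$ be an irreducible representation of $G$. For $\eta\in\fg$ and a lattice $L$ contained in a conjugate of $L_0$, put
\[m_\pi(\eta,L)=\frac1{\vol L}\tr\int_L\psi\langle-\eta,X\rangle\,\pi(\exp X)\,dX.\]
This number is invariant under simultaneous conjugation of $\eta$ and $L$. For $L'\subseteq L$, it satisfies
\begin{equation}\label{eq:add}
m_\pi(\eta,L')=\sum_{\eta'\in(\eta+L'^\perp)/L^\perp}m_\pi(\eta',L).
\end{equation}
By (L4) applied to $p^{-1}L_0$, we have $m_\pi(\eta,L_0)\geq0$. Define
\[\Sigma(\pi)=\{\eta\in\fg:m_\pi(\eta,L_0)>0\}.\]
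It is stable under $\exp L_0$. It is non-empty by (\ref{eq:add}), because $\pi$ is smooth.

\begin{lemma}\label{lem:move}
Fix $g\in G$. For every $\pi$ and every $\eta\in\Sigma(\pi)$, the set $\Sigma(\pi)$ contains an element $\Ad(g)\eta+O(1)$.
\end{lemma}

\begin{proof}
Put $L'=L_0\cap\Ad(g)L_0$. By (\ref{eq:add}) with $L=\Ad(g)L_0$ and by positivity, $m_\pi(\Ad(g)\eta,L')>0$. By (\ref{eq:add}) with $L=L_0$, the set $\Sigma(\pi)$ meets $\Ad(g)\eta+L'^\perp$.
\end{proof}

\subsection{Sequences of representations}\label{sec:sequences}

\begin{prop}\label{prop:sequence}
Let $(\pi_k)$ be any sequence of irreducible representations of $G$. After passing to a subsequence, there are $M$, $a$, a level $e$, and regular characters $\ph_k$ of $M$ of class $a$, such that $\nu(\ph_k)\to\infty$ and $\pi_k$ contains the type $(\ph_k,e)$.
\end{prop}

\begin{proof}
Write $\Sigma_k=\Sigma(\pi_k)$. Call a twisted Levi subgroup $M$ \emph{adapted} if, along some subsequence, there are elements
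\[\eta_k=\xi_k+Y_k\in\Sigma_k,\qquad\xi_k\in\fz,\quad Y_k\in[\fm,\fm],\]
such that $\nu(\xi_k)/y_k\to\infty$, where $y_k=\max(1,|Y_k|)$. The group $G$ is adapted, since $\nu=\infty$ for it.

Choose an adapted $M$ of least dimension and pass to its subsequence. Among the elements of $\Sigma_k\cap\fm$ whose central component has regularity at least $\nu(\xi_k)$, choose one with the least $y_k$, and call it $\eta_k$ again. We claim that $y_k$ is bounded.

Suppose that it is not. Along a subsequence, we may write $Y_k=s_kW_k$ with $s_k\in F$, $|s_k|=y_k\to\infty$, and $W_k\to W\in[\fm,\fm]$. Fix $g\in M$. By Lemma \ref{lem:move}, the set $\Sigma_k$ contains an element $\xi_k+\Ad(g)Y_k+O(1)$. Lemma \ref{lem:slice} applies to this element for large $k$, and the conjugating element lies in $\exp L_0$. So we get an element
\begin{equation}\label{eq:moved}
\xi'_k+s_kW'_k\in\Sigma_k,\qquad\xi'_k=\xi_k+O(1)\in\fz,\qquad W'_k\in[\fm,\fm],\quad W'_k\to\Ad(g)W.
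\end{equation}
We have $\nu(\xi'_k)=\nu(\xi_k)$ for large $k$. Let $W=W_s+W_n$ be the Jordan decomposition. We distinguish two cases.
\begin{enumerate}[(i)]
\item Suppose that $W_s=0$. By the Jacobson--Morozov theorem, we can choose $g$ with $|\Ad(g)W|<1$. Then (\ref{eq:moved}) contradicts the minimality of $y_k$.
\item Suppose that $W_s\neq0$. Its centralizer $M_1$ in $M$ is a twisted Levi subgroup of $G$ of smaller dimension. Write $\fm=\fm_1\oplus V_1$. The map $V_1\times\fm_1\to\fm$ given by $(X,U)\mapsto\Ad(\exp X)U$ is a local analytic isomorphism at $(0,W_s)$.

Given a small $\delta>0$, choose $g\in M_1$ with $|\Ad(g)W_n|<\delta$. For large $k$, we can then conjugate (\ref{eq:moved}) by an element of $M\cap\exp L_0$ to an element
\[\xi'_k+s_k(W_s+O(\delta))\in\Sigma_k\cap\fm_1.\]
Its component in $[\fm_1,\fm_1]$ is $O(\delta y_k)$. On its central component, the weights occurring in $V_1$ have size $\asymp y_k$, and those occurring in $V$ have size at least $\nu(\xi_k)$. These constants do not depend on $\delta$. If we let $\delta$ tend to $0$ slowly with $k$, we see that $M_1$ is adapted. This contradicts the choice of $M$.
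\end{enumerate}

So $Y_k$ is bounded and $\nu(\xi_k)\to\infty$. Choose characters $\ph_k$ belonging to $\xi_k$, and pass to a subsequence of constant class $a$. Choose a level $e=(L,\Lambda)$ with $L\subseteq L_0$ and $\psi\langle Y_k,L\rangle=1$ for all $k$. For large $k$, we have $\fk\subseteq L_0$ and $\eta_k\in\xi_k+\fk^\perp$. By (\ref{eq:add}),
\[\dim e^G\pi_k=m_{\pi_k}(\xi_k,\fk)\geq m_{\pi_k}(\eta_k,L_0)>0.\qedhere\]
\end{proof}

\subsection{Finiteness}

By a \emph{datum} we mean a triple $\mathbf d=(M,a,e_j)$, with $M$ in a fixed set of representatives for the conjugacy classes. There are countably many data.

\begin{thm}\label{thm:exhaust}
Assign to each datum $\mathbf d$ any number $N(\mathbf d)$ that is large enough for Theorem \ref{thm:hecke}. Then there is a finite set of data with the following property. Every irreducible smooth representation of $G$ is $\pi(\ph,\rho)$ for some $\mathbf d=(M,a,e)$ in this set, some $\ph$ of class $a$ with $\nu(\ph)\geq N(\mathbf d)$, and some $\rho$ of level $e$.
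\end{thm}

\begin{proof}
Enumerate the data. If the theorem fails, there is for each $k$ a representation $\pi_k$ that does not arise from any of the first $k$ data. Apply Proposition \ref{prop:sequence}. By Remark \ref{rmk:change}, we may assume that the resulting triple is one of our data. By Theorem \ref{thm:hecke}, infinitely many $\pi_k$ arise from it. This is a contradiction.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\begin{proof}[Proof of Corollary \ref{cor:finite}]
By Harish-Chandra's finiteness theorem \cite[VIII.1.2]{Wal}, a group has only finitely many square-integrable representations of a given level, up to unramified twist. For $M=G$ we have $\pi(\ph,\rho)=\ph\otimes\rho$. Also $D\in q^{\mathbb Z/2}$. So (i) and (ii) follow from Theorem \ref{thm:exhaust} and Proposition \ref{prop:degree}.

For (iii), suppose that there is an infinite sequence of pairwise inequivalent blocks $\mathfrak s_k$. By generic irreducibility, we may choose an irreducible $\pi_k\in\mathfrak s_k$ that is fully induced from a supercuspidal representation. The restriction of an induced representation to a compact subgroup does not change under unramified twists of the inducing representation. So every type that occurs in an irreducible object of $\mathfrak s_k$ occurs in $\pi_k$. Choose a subsequence, and $M$, $a$, $e$, and $\ph_k$, by Proposition \ref{prop:sequence}.

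We claim that, for some $j$ and infinitely many $k$, every irreducible object of $\mathfrak s_k$ contains $(\ph_k,e_j)$. If not, there are $k_1<k_2<\cdots$ and irreducible $\pi'_j\in\mathfrak s_{k_j}$ that do not contain $(\ph_{k_j},e_j)$. Along a subsequence, $\pi'_j$ contains a type $(\ph'_j,e')$ as in Proposition \ref{prop:sequence}. This type and $(\ph_{k_j},e)$ both occur in $\pi_{k_j}$, so they intertwine. By Lemma \ref{lem:intertwine} and Remark \ref{rmk:change}, the representation $\pi'_j$ then contains $(\ph_{k_j},e_{j_0})$ for a fixed $j_0$. For $j\geq j_0$ this is a contradiction, and the claim follows.

For these $k$, the block $\mathfrak s_k$ is equivalent to the category of modules over a direct factor of $e_j^G\cH e_j^G$. When $k$ is large, this algebra is isomorphic to $e_j\cJ e_j$. By (\ref{eq:finite}) there are only finitely many such factors, which contradicts the choice of the $\mathfrak s_k$.
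\end{proof}

\section{Comparing characters}\label{sec:char}

We first prove an averaged form of Theorem \ref{thm:B}, and then remove the average by Fourier analysis on a maximal torus. We use the theorem of Harish-Chandra that characters are locally constant functions on the regular set.

\subsection{The averaged identity}

\begin{prop}\label{prop:weak}
Let $h\in C_c^\infty(M)$ be supported on elements that are regular semisimple in $G$. There is $f_h\in\cJ$ with the following properties.
\begin{enumerate}[(i)]
\item For every irreducible $\rho$, we have $\tr(\rho\otimes\omega)(f_h)=\int_M\Theta_\rho\Theta_\omega h\,dm$.
\item If $\ph$ is sufficiently regular, then $f_h^Gdg$ is an average of conjugates of the measure $\ph^{-1}h\,dm$ by elements $\exp(tv)$. In particular, for every irreducible $\pi$,
\[\tr\pi(f_h^G)=\int_M\Theta_\pi\,\ph^{-1}h\,dm.\]
\end{enumerate}
\end{prop}

\begin{proof}
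The operator $1-m$ is invertible on $V$ for $m$ in the support $S$ of $h$. After a partition of $S$, we may assume that there are lattices $\Lambda$ and $\Lambda'$ with $(1-m)\Lambda=\Lambda'$ for all $m\in S$. Scale both so that $\Lambda'$ is isotropic, Proposition \ref{prop:weil} applies to $\Lambda'$ on $S$, and $\psi(\frac12b(v,mv))=1$ for $v\in\Lambda$ and $m\in S$. Put
\[f_h(v,m)=\vol(\Lambda')^{-1}1_{\Lambda'}(v)\,h(m).\]
It acts on $\rho\otimes\omega$ as $\int h(m)\,\rho(m)\otimes P_{\Lambda'}\omega(m)\,dm$. This gives (i).

For $(v,m)\in\Lambda\times S$, Lemma \ref{lem:contract} gives
\[\exp(tv)\,m\exp(-tv)=\exp(tv)\exp(-t\,mv)\,m=\exp(tu)\exp(Y)\,m,\]
with $\ph(\exp Y)=1$. The map $(v,m)\mapsto(u,\exp(Y)m)$ differs from the bijection
\[\Lambda\times S\to\Lambda'\times S,\qquad(v,m)\mapsto((1-m)v,m),\]
by $O(\eps)$, both in its values and in its Lipschitz constant. By the ultrametric inverse function theorem, it is the composite of this bijection with a measure-preserving bijection of $\Lambda'\times S$ that moves points by $O(\eps)$. For small $\eps$, the latter leaves $h$ unchanged. Hence conjugation carries the measure $\vol(\Lambda)^{-1}\ph^{-1}h\,dv\,dm$ on $\Lambda\times S$ to $f_h^Gdg$.
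\end{proof}

We record two consequences. Both hold for fixed $h$ and $e$ and for sufficiently regular $\ph$.
\begin{enumerate}[(W1)]
\item If $\rho$ has level $e$ and $\pi=\pi(\ph,\rho)$, then $\int\Theta_\pi\ph^{-1}h\,dm=\int\Theta_\rho\Theta_\omega h\,dm$. This follows from (\ref{eq:trace}).
\item If $\pi$ is irreducible and $\int\Theta_\pi\ph^{-1}h\,dm\neq0$, then $\pi$ contains the type $(\ph,e')$, where $e'$ is any fixed level with $f_h\in e'\cJ e'$.
\end{enumerate}
The same statements hold with $h\,dm$ replaced by a smooth compactly supported measure on the $G$-regular part of a maximal torus of $M$. Indeed, the average of such a measure under conjugation by a compact open subgroup of $M$ has the form $h\,dm$.

\subsection{The pointwise identity}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may fix the class $a$. Let $\gamma$ be strongly regular, with centralizer $T$. Choose a small lattice $\ft_0\subset\ft$ such that $\gamma\exp\ft_0$ consists of strongly regular elements. By compactness it is enough to prove the identity on this set.

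Let $g_1,\dots,g_r$ represent the finitely many cosets $Mg$ with $gTg^{-1}\subseteq M$, where possibly $r=0$. Put
\[F_i(x)=(\ph\,\Theta_\rho\Theta_\omega)(g_ixg_i^{-1}),\qquad\xi_i=\Ad(g_i^{-1})\xi\in\ft.\]
We have to show that $\Theta_\pi=\sum F_i$, where $\pi=\pi(\ph,\rho)$. For a locally constant function $F$ on $\gamma\exp\ft_0$ and $\eta\in\ft$, put
\[\widehat F(\eta)=\int_{\ft_0}F(\gamma\exp X)\,\psi\langle-\eta,X\rangle\,dX.\]

\emph{Step 1.} We claim that there is a lattice $B\subset\ft$ such that $\widehat\Theta_\pi$ is supported in $\bigcup_i(\xi_i+B)$, for all sufficiently regular $\ph$ and all $\rho$ of level $e$.

Suppose not. Then there are representations $\pi_k=\pi(\ph_k,\rho_k)$ with $\nu(\ph_k)\to\infty$, and elements $\eta_k$ with $\widehat\Theta_{\pi_k}(\eta_k)\neq0$, such that $|\eta_k-\xi_{k,i}|\to\infty$ for each $i$. Along a subsequence, each root of $T$ is either bounded on $\eta_k$ or tends to infinity. The bounded roots form a $\Gamma$-stable set, which contains every root in its rational span. They are therefore the roots of a twisted Levi subgroup $M'\supseteq T$. We have
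\[\eta_k=\xi'_k+O(1),\qquad\xi'_k\in\fz',\qquad\nu(\xi'_k)\to\infty.\]

Choose characters $\ph'_k$ of $M'$ belonging to $\xi'_k$. The characters $X\mapsto\ph'_k(\exp X)\psi\langle-\eta_k,X\rangle$ of $\ft_0$ are trivial on a fixed sublattice. So we may assume that they, and the class of $\ph'_k$, are independent of $k$. By (W2) for $M'$, the representation $\pi_k$ contains a type $(\ph'_k,e')$ of fixed level.

This type intertwines with $(\ph_k,e)$. By Lemma \ref{lem:intertwine}, there is $n$ with $nM'n^{-1}=M$ and $\Ad(n)\xi'_k=\xi_k+O(1)$. Since $nTn^{-1}\subseteq M$, we have $n\in Mg_i$ for some $i$. Hence $\eta_k=\xi_{k,i}+O(1)$, which is a contradiction.

\emph{Step 2.} Apply Step 1 with $M$ in place of $G$, with the twisted Levi subgroup $M$ itself, and with the trivial character. It shows that the Fourier coefficients of $\Theta_\rho$ on $g_i\gamma\exp(\ft_0)g_i^{-1}$ have bounded support, uniformly in $\rho$. The function $\Theta_\omega$ is fixed and locally constant. So, after enlarging $B$, each $\widehat F_i$ is supported in $\xi_i+B$.

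These cosets are disjoint for sufficiently regular $\ph$. Indeed, if $\xi_j-\xi_i\in B$, then $\Ad(g_ig_j^{-1})\xi-\xi$ is a bounded element of $\fm$. Lemma \ref{lem:intertwine}(i) then gives $g_ig_j^{-1}\in M$.

\emph{Step 3.} Let $\eta\in\xi_i+B$. The character $X\mapsto\psi\langle-\eta,X\rangle$ of $\ft_0$ is the product of $\ph(g_i\exp(X)g_i^{-1})^{-1}$ with one of finitely many fixed characters. By (W1), we get $\widehat\Theta_\pi(\eta)=\widehat F_i(\eta)$. Thus $\Theta_\pi$ and $\sum F_i$ have the same Fourier coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bound}]
It is enough to treat $\Omega=\gamma\exp\ft_0$. First fix a datum, and let $\ph$ be sufficiently regular. By the preceding proof, $\Theta_\pi$ has a bounded number of non-zero Fourier coefficients on $\Omega$. Each has absolute value $|\tr\pi(f_h^G)|$, for one of finitely many fixed $f_h$ in an algebra $e'\cJ e'$.

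If $\pi$ is unitary, this is at most $\|f_h\|_1\dim(e'^G\pi)$. The dimension is bounded, by Theorem \ref{thm:hecke} and (\ref{eq:finite}). So the unitary representations that arise from this datum, with $\nu(\ph)$ above some threshold, have uniformly bounded characters on $\Omega$. Now apply Theorem \ref{thm:exhaust} with these thresholds.
\end{proof}

\section{Wild rectifiers and transfer factors}\label{sec:rect}

Let $G=\GL_n(F)$ and $M=\GL_m(E)$, with $n=m[E:F]$. Then $\fz=E$. We regard characters of $E^\times$ as characters of $M$ through the determinant. We compute $\Delta$ in section \ref{sec:explicit}, prove Theorem \ref{thm:C} in section \ref{sec:AI}, and determine its range in section \ref{sec:galois}.

\subsection{The explicit factor}\label{sec:explicit}

The set $R$ consists of the pairs $\alpha=(i,j)$ of distinct embeddings $E\to\bar F$, and $\alpha(\xi)=i(\xi)-j(\xi)$. In (\ref{eq:mu}) we wrote $\chi_g$ for $\chi_{(1,g)}$. For $\gamma\in M$, let $x_{i,1},\dots,x_{i,m}$ be the eigenvalues of $i(\gamma)$, and put
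\[r_\alpha(\gamma)=\prod_{k,l}\frac{x_{i,k}-x_{j,l}}{a_\alpha}.\]
We have $r_{-\alpha}=r_\alpha$, so $r_\alpha(\gamma)\in F_{\pm\alpha}$. Moreover
\[\det\big((\gamma-1)/a_\alpha\,|\,V_\alpha\big)=r_\alpha(\gamma)\,j(\det\gamma)^{-m}.\]
Insert this into (\ref{eq:Delta}) and use $\chi_{-\alpha}=\chi_\alpha^{-1}$. The terms $\chi_\alpha(r_\alpha)$ for asymmetric $\alpha$ cancel in pairs, and we get
\begin{equation}\label{eq:DeltaGL}
\Delta(\gamma)=\lambda_M^{-1}\,\mu(\det\gamma)^m\prod_{\alpha\in\Gamma\backslash R,\ \text{symmetric}}\kappa_\alpha(r_\alpha(\gamma)).
\end{equation}
For $m=1$ this is the computation of $\Delta_{\mathrm{II}}\Delta_{\mathrm{III}_2}$ in \cite{Tam}.

\subsection{Automorphic induction}\label{sec:AI}

Let $K/F$ be a cyclic subextension of $E/F$ of prime degree $\ell$, and let $\kappa$ be a character of $F^\times$ with kernel $N_{K/F}K^\times$. Put $H=\GL_{n/\ell}(K)\supseteq M$, with Lie algebra $\mathfrak h$. Let $R_H\subseteq R$ be the set of pairs of embeddings that agree on $K$.

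We use the following theorem of Henniart and Herb \cite{HH}. Let $\pi_H$ be a supercuspidal representation of $H$ whose conjugates under $\Gal(K/F)$ are distinct. Its automorphic induction $\Pi$ is supercuspidal, and there is an isomorphism $\Psi:(\kappa\circ\det)\otimes\Pi\to\Pi$. The distribution $f\mapsto\tr(\Psi\,\Pi(f))$ is given on the regular set by a locally constant function $\Theta^\kappa_\Pi$. For $\gamma\in H$ that is elliptic regular in $G$, it satisfies
\begin{equation}\label{eq:HH}
\Theta^\kappa_\Pi(\gamma)=c\,\frac{\kappa(c_1P(\gamma))}{|\det(1-\gamma\,|\,\fg/\mathfrak h)|^{1/2}}\sum_{\sigma\in\Gal(K/F)}\Theta_{\pi_H^\sigma}(\gamma).
\end{equation}
Here $c\neq0$ is a constant, and $P(\gamma)$ is the product of the pairwise resultants of the $\ell$ conjugates of the characteristic polynomial of $\gamma$ over $K$. The fixed element $c_1\in K^\times$ is chosen so that $c_1P(\gamma)\in F^\times$. The parameter of $\Pi$ is induced from that of $\pi_H$ \cite{Hen}.

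\begin{lemma}\label{lem:HH}
On the $G$-regular part of $M$, the function $\kappa(c_1P(\gamma))$ is a constant multiple of $\prod\kappa_\alpha(r_\alpha(\gamma))$, where $\alpha$ runs through the symmetric orbits in $R\smallsetminus R_H$.
\end{lemma}

\begin{proof}
Up to a constant, $P(\gamma)$ is the product of $r_\alpha(\gamma)$ over $(R\smallsetminus R_H)/\{\pm1\}$. This is the product of $N_{F_{\pm\alpha}/F}(r_\alpha(\gamma))$ over the orbits of $\Gamma\times\{\pm1\}$.

If $\alpha$ is asymmetric, then $F_{\pm\alpha}\supseteq K$, so $\kappa\circ N_{F_{\pm\alpha}/F}=1$. If $\alpha=(i,j)$ is symmetric, an element of $\Gamma$ that exchanges $i$ and $j$ acts non-trivially on $K$. Then $\ell=2$, $F_\alpha=KF_{\pm\alpha}$, and $\kappa\circ N_{F_{\pm\alpha}/F}=\kappa_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We fix the class $a$ and argue by induction on $[E:F]$. The case $E=F$ is trivial. Otherwise, choose $K$ as above so that $E/K$ is a tower of cyclic extensions.

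We apply the preceding sections also to $H$ over $K$, with the character $\psi\circ\tr_{K/F}$ and with the $a$-data and $\chi$-data restricted to $R_H$. Write $\mu=\mu_H\mu'$ according to the partition of $R$ into $R_H$ and its complement. Put
\[\pi_H=\pi(\ph,\rho\otimes\mu'^{\,m}),\]
a supercuspidal representation of $H$. By induction, its parameter is $\Ind_{E/K}(\tau\otimes\ph\mu^m)$.

In the rest of the proof, $h\in C_c^\infty(M)$ runs through a fixed finite set of functions supported on elliptic regular elements of $G$, and $\ph$ is sufficiently regular. We enlarge this set finitely many times. We include in it a function $h_0$ with $\int\Theta_\rho\Theta_\omega h_0\,dm\neq0$.

We first show that, for $\sigma\neq1$, the representation $\pi_H^\sigma$ contains no type $(\ph,e')$ of fixed level. The action of $\sigma$ on $H$ is conjugation by an element $s\in G\smallsetminus H$, and $\pi_H^\sigma$ contains the $s$-conjugate of a type attached to $\ph$. If it also contained $(\ph,e')$, Lemma \ref{lem:intertwine} for $H$ would give $n\in H$ such that $\Ad(ns)\xi-\xi$ is a bounded element of $\fz$. Then Lemma \ref{lem:intertwine}(i) for $G$ would give $ns\in M$, so that $s\in H$. This is a contradiction.

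In particular, the conjugates of $\pi_H$ are distinct, and its automorphic induction $\Pi$ is supercuspidal. It remains to show that $\Pi\cong\pi(\ph,\rho)$.

The character $\kappa\circ\det$ is trivial on $M$ and on the elements $\exp(tv)$. So $\Psi$ commutes with every $\Pi(f^G)$, and $\Theta_\Pi^\kappa$ is invariant under conjugation by $\exp(tv)$. By Proposition \ref{prop:weak}(ii),
\[\tr(\Psi\,\Pi(f_h^G))=\int_M\Theta^\kappa_\Pi\,\ph^{-1}h\,dm.\]
Insert (\ref{eq:HH}). The terms with $\sigma\neq1$ vanish by (W2) for $H$, and the term $\sigma=1$ is given by (W1) for $H$. By (\ref{eq:DeltaGL}) and Lemma \ref{lem:HH}, the factor $\Delta$ for $H$, multiplied by $\kappa(c_1P)\,(\mu'\circ\det)^m$, is a constant multiple of the factor $\Delta$ for $G$. Hence
\begin{equation}\label{eq:twisted}
\tr(\Psi\,\Pi(f_h^G))=c_2\int_M\Theta_\rho\Theta_\omega h\,dm,
\end{equation}
with $c_2\neq0$ independent of $h$.

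Taking $h=h_0$, we see that $\Pi$ contains a type $(\ph,e')$ of fixed level. So $\Pi=\pi(\ph,\rho')$ for a supercuspidal $\rho'$ of level $e'$. For each fixed deeper level $e''$, the space $e''^G\Pi$ is a simple module over an algebra generated by elements of the form $f^G$. So $\Psi$ acts on it by a scalar. By (\ref{eq:twisted}) and (W1),
\[\int_M\Theta_{\rho'}\Theta_\omega h\,dm=c_3\int_M\Theta_\rho\Theta_\omega h\,dm,\qquad c_3\neq0.\]
Applying this to $h_0$ and to its translate by $\varpi$ shows that $\varpi$ acts on $\rho$ and on $\rho'$ by the same scalar. So $\rho'$ lies in a fixed finite set of supercuspidal representations, which we may take to contain $\rho$. By the orthogonality relations, their characters are linearly independent on the elliptic $G$-regular elements of $M$. Finitely many $h$ witness this independence. Therefore $\rho'\cong\rho$.
\end{proof}

\subsection{The Galois side}\label{sec:galois}

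The Langlands parameters of $\GL_n$ satisfy the analogue of Theorem \ref{thm:exhaust}. Consider the countable set of pairs $(E,\tau)$, where $E/F$ is finite and $\tau$ is an irreducible representation of the Weil group $W_E$ with finite image.

\begin{prop}\label{prop:galois}
Fix $n$, and assign a number $N(E,\tau)$ to each pair. There is a finite set of pairs such that every irreducible smooth representation of $W_F$ of dimension $n$ is an unramified twist of $\Ind_{E/F}(\tau\otimes\ph)$, with $(E,\tau)$ in this set and $\nu(\ph)\geq N(E,\tau)$.
\end{prop}

\begin{proof}
Let $(\sigma_k)$ be a sequence of such representations with finite image. As in Theorem \ref{thm:exhaust}, it is enough to find a subsequence of the form $\Ind_{E/F}(\tau\otimes\ph_k)$ with $\nu(\ph_k)\to\infty$.

By Jordan's theorem, the image of $\sigma_k$ has an abelian normal subgroup of bounded index. The field $F$ has finitely many extensions of each degree. So there is a fixed finite Galois extension $L/F$ such that every $\sigma_k|W_L$ is a sum of characters. Choose one such character $\vartheta_k$, and write $\vartheta_k(\exp x)=\psi(\tr_{L/F}(\beta_kx))$ for $x\in p^2\fo_L$.

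Along a subsequence, for each $g\in\Gal(L/F)$ the difference $g\beta_k-\beta_k$ either stays bounded or tends to infinity. The elements of the first kind form a subgroup $\Gal(L/E)$. Averaging over this subgroup gives $\beta_k=\xi_k+O(1)$, with $\xi_k\in E$ and $\nu(\xi_k)\to\infty$. Choose characters $\ph_k$ of $E^\times$ belonging to $\xi_k$.

For large $k$, the stabilizer of $\vartheta_k$ lies in $W_E$. By Clifford theory, $\sigma_k=\Ind_{E/F}(\tau_k\otimes\ph_k)$, where $\tau_k|W_L$ is a sum of conjugates of $\vartheta_k\cdot(\ph_k\circ N_{L/E})^{-1}$. This character has bounded conductor. So the $\tau_k$ are finite in number up to unitary unramified twists, which we absorb into $\ph_k$.
\end{proof}

\begin{rmk}
Suppose that $\sigma=\Ind_{E/F}(\tau\otimes\ph)$ has nilpotent projective image, for instance a $p$-group. Then $E$ lies in the extension cut out by the projective representation, so $E/F$ is a tower of cyclic extensions. Thus, for given $F$ and $n$, Theorem \ref{thm:C} and Proposition \ref{prop:galois} express the Langlands correspondence for all such $\sigma$ in terms of its values at finitely many $\tau$. We expect Theorem \ref{thm:C} to hold for every $E/F$, but the proof above does not give this.\qed
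\end{rmk}

\begin{thebibliography}{AFMO24}

\bibitem[AFMO24]{AFMO} J.~Adler, J.~Fintzen, M.~Mishra, and K.~Ohara. Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms. Preprint, 2024.

\bibitem[AS09]{AS} J.~Adler and L.~Spice. Supercuspidal characters of reductive $p$-adic groups. \emph{Amer. J. Math.}, 131, 2009.

\bibitem[BD84]{BD} J.~Bernstein. Le ``centre'' de Bernstein (r\'edig\'e par P.~Deligne). In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}. Hermann, 1984.

\bibitem[BH05--10]{BH-ET} C.~Bushnell and G.~Henniart. The essentially tame local Langlands correspondence, I--III. \emph{J. Amer. Math. Soc.}, 18, 2005; \emph{Compos. Math.}, 141, 2005; \emph{Proc. Lond. Math. Soc.}, 101, 2010.

\bibitem[BH14]{BH-eff} C.~Bushnell and G.~Henniart. To an effective local Langlands correspondence. \emph{Mem. Amer. Math. Soc.}, 231, 2014.

\bibitem[BH19]{BH-Car} C.~Bushnell and G.~Henniart. Local Langlands correspondence and ramification for Carayol representations. \emph{Compos. Math.}, 155, 2019.

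\bibitem[BK93]{BK} C.~Bushnell and P.~Kutzko. \emph{The admissible dual of $\GL(N)$ via compact open subgroups}. Princeton University Press, 1993.

\bibitem[Bou72]{Bou} N.~Bourbaki. \emph{Groupes et alg\`ebres de Lie, Chapitres II et III}. Hermann, 1972.

\bibitem[BS08]{BS} M.~Boyarchenko and M.~Sabitova. The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem. \emph{Israel J. Math.}, 165, 2008.

\bibitem[CF26]{CF} S.~Cotner and T.~Feng. Local Langlands functoriality for Yu's supercuspidals, I and II. \texttt{arXiv:2609.16381} and \texttt{arXiv:2609.16387}, 2026.

\bibitem[DS18]{DS} S.~DeBacker and L.~Spice. Stability of character sums for positive-depth, supercuspidal representations. \emph{J. Reine Angew. Math.}, 742, 2018.

\bibitem[Duf82]{Du} M.~Duflo. Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques. \emph{Acta Math.}, 149, 1982.

\bibitem[Fin21]{Fin} J.~Fintzen. Types for tame $p$-adic groups. \emph{Ann. of Math.}, 193, 2021.

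\bibitem[FKS23]{FKS} J.~Fintzen, T.~Kaletha, and L.~Spice. A twisted Yu construction, Harish-Chandra characters, and endoscopy. \emph{Duke Math. J.}, 172, 2023.

\bibitem[FS25]{FS} J.~Fintzen and D.~Schwein. Construction of tame supercuspidal representations in arbitrary residue characteristic. \texttt{arXiv:2501.18553}, 2025.

\bibitem[Hen01]{Hen} G.~Henniart. Sur la conjecture de Langlands locale pour $\GL_n$. \emph{J. Th\'eor. Nombres Bordeaux}, 13, 2001.

\bibitem[HH95]{HH} G.~Henniart and R.~Herb. Automorphic induction for $\GL(n)$ (over local non-Archimedean fields). \emph{Duke Math. J.}, 78, 1995.

\bibitem[HM90]{HM} R.~Howe and A.~Moy. Minimal $K$-types for $\GL_n$ over a $p$-adic field. \emph{Ast\'erisque}, 171--172, 1989; Hecke algebra isomorphisms for $\GL_n$ over a $p$-adic field. \emph{J. Algebra}, 131, 1990.

\bibitem[How73]{Ho-char} R.~Howe. On the character of Weil's representation. \emph{Trans. Amer. Math. Soc.}, 177, 1973.

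\bibitem[How77a]{Ho-Kir} R.~Howe. Kirillov theory for compact $p$-adic groups. \emph{Pacific J. Math.}, 73, 1977.

\bibitem[How77b]{Ho-tame} R.~Howe. Tamely ramified supercuspidal representations of $\mathrm{Gl}_n$. \emph{Pacific J. Math.}, 73, 1977.

\bibitem[JZ06]{JZ} A.~Jaikin-Zapirain. Zeta function of representations of compact $p$-adic analytic groups. \emph{J. Amer. Math. Soc.}, 19, 2006.

\bibitem[Kal19a]{Kal} T.~Kaletha. Regular supercuspidal representations. \emph{J. Amer. Math. Soc.}, 32, 2019.

\bibitem[Kal19b]{Kal-cov} T.~Kaletha. On $L$-embeddings and double covers of tori over local fields. \texttt{arXiv:1907.05173}, 2019.

\bibitem[Kaz86]{Kaz} D.~Kazhdan. Representations of groups over close local fields. \emph{J. Analyse Math.}, 47, 1986.

\bibitem[Kim07]{Kim} J.-L.~Kim. Supercuspidal representations: an exhaustion theorem. \emph{J. Amer. Math. Soc.}, 20, 2007.

\bibitem[KST20]{KST} J.-L.~Kim, S.~W.~Shin, and N.~Templier. Asymptotic behavior of supercuspidal representations and Sato--Tate equidistribution for families. \emph{Adv. Math.}, 362, 2020.

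\bibitem[Kud94]{Kud} S.~Kudla. Splitting metaplectic covers of dual reductive pairs. \emph{Israel J. Math.}, 87, 1994.

\bibitem[Kut80]{Ku} P.~Kutzko. The Langlands conjecture for $\mathrm{Gl}_2$ of a local field. \emph{Ann. of Math.}, 112, 1980.

\bibitem[LS87]{LS} R.~Langlands and D.~Shelstad. On the definition of transfer factors. \emph{Math. Ann.}, 278, 1987.

\bibitem[M{\oe}90]{Moe} C.~M{\oe}glin. Sur la correspondance de Langlands--Kazhdan. \emph{J. Math. Pures Appl.}, 69, 1990.

\bibitem[MP94]{MP} A.~Moy and G.~Prasad. Unrefined minimal $K$-types for $p$-adic groups. \emph{Invent. Math.}, 116, 1994.

\bibitem[NV21]{NV} P.~Nelson and A.~Venkatesh. The orbit method and analysis of automorphic forms. \emph{Acta Math.}, 226, 2021.

\bibitem[Ste08]{St} S.~Stevens. The supercuspidal representations of $p$-adic classical groups. \emph{Invent. Math.}, 172, 2008.

\bibitem[Tam12]{Tam} G.~K.-F.~Tam. Transfer relations in essentially tame local Langlands correspondence. \texttt{arXiv:1205.2179}, 2012.

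\bibitem[Tho08]{Th} T.~Thomas. The character of the Weil representation. \emph{J. Lond. Math. Soc.}, 77, 2008.

\bibitem[Wal03]{Wal} J.-L.~Waldspurger. La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra). \emph{J. Inst. Math. Jussieu}, 2, 2003.

\bibitem[Wei64]{Weil} A.~Weil. Sur certains groupes d'op\'erateurs unitaires. \emph{Acta Math.}, 111, 1964.

\end{thebibliography}
\end{document}
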